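\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem*{thm*}{Theorem}
\swapnumbers
\newtheorem{lma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bd}{\partial}
\newcommand{\mcG}{\mathcal G}
\newcommand{\mcH}{\mathcal H}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Euclidean Space Has Exotic Bi-Lipschitz Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $n\ge5$ we construct a metric space $X$ that is not a Lipschitz
manifold, although $X\times\R$ is bi-Lipschitz equivalent to $\R^{n+1}$. This
is a Lipschitz counterpart of Bing's theorem on the dogbone space. In these
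dimensions every such factor is a topological manifold, so the classical
examples cannot serve. The obstruction we use is Whitehead torsion.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

A space $X$ is a \emph{factor} of $\R^{n+1}$ if $X\times\R$ is equivalent to
$\R^{n+1}$. The \emph{cancellation problem} asks whether every factor is
equivalent to $\R^n$, and the answer depends on the category. We treat metric
spaces and bi-Lipschitz maps, and show that cancellation fails, even locally,
for every $n\ge5$. We first recall what happens for homeomorphisms, where Bing
\cite{Bing} made the following discovery.
\begin{quote}\em
There is a space $X$ that is not a manifold, but for which $X\times\R$ is
homeomorphic to $\R^4$.
\end{quote}
Many such spaces are now known. By the work of Edwards and Cannon they include
the open cone over any homology sphere of dimension at least three that is not
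simply connected; see \cite{Dav}.

It is natural to ask whether this can happen with metric control. Semmes
discusses manifold factors from this point of view in \cite[\S\S5--7]{Sem01}.
For the cones just mentioned, Siebenmann and Sullivan \cite{SS} ruled it out.
\begin{quote}\em
If a simplicial complex, with its usual metric, is a Lipschitz manifold, then
the link of each simplex is a homotopy sphere.
\end{quote}
Semmes \cite{Sem96a} put well behaved metrics on several classical
decomposition spaces. Heinonen and Semmes \cite{HS} asked whether the one
arising from the Whitehead continuum acquires a quasisymmetric parametrization
after multiplication by a Euclidean space, and obstructions were found by
Heinonen and Wu \cite{HW} and by Pankka and Wu \cite{PW}. There are also
metrics on $\R^n$ that resemble the Euclidean metric but admit no bi-Lipschitz
embedding into any Euclidean space \cite{Sem96b,Laa}; of course these are not
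factors. To our knowledge, the bi-Lipschitz cancellation problem for $\R^n$ had
not been decided in any dimension $n\ge2$.

We prove the following.

\begin{thm*}
Let $n\ge5$.
\begin{itemize}
\item[(A)] There is a metric space $X$ such that $X\times\R$ is bi-Lipschitz
equivalent to $\R^{n+1}$, while some point of $X$ has no neighborhood that
admits a bi-Lipschitz embedding into $\R^n$.
\item[(B)] If $Z$ is a metric space and $Z\times\R^k$ is bi-Lipschitz
equivalent to $\R^{n+k}$ for some $k\ge1$, then $Z$ is a topological
$n$-manifold. The space constructed for {\rm(A)} is homeomorphic to $\R^n$.
\item[(C)] There is a one-parameter group of uniformly bi-Lipschitz
homeomorphisms of $\R^{n+1}$ that is topologically conjugate to a group of
translations and whose orbits are uniformly bi-Lipschitz lines, such that no
bi-Lipschitz homeomorphism of $\R^{n+1}$ carries the orbits onto parallel lines.
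\end{itemize}
\end{thm*}

Thus $X$ is not a Lipschitz manifold, yet it sits in $\R^{n+1}$ as a
hypersurface that has a bi-Lipschitz product neighborhood. Consequently, for
$n\ge5$, no list of conditions that pass from $X\times\R$ to $X$ can
characterize $\R^n$ up to bi-Lipschitz equivalence. Part (B) shows that no
choice of metric turns a non-manifold factor of dimension $n\ge5$ into an
example for (A). Its proof is a short general position argument in the spirit
of \cite{LV,SS}, and it may be known to experts. We do not decide the
cancellation problem for $n=2,3,4$.

\smallskip
The idea of the proof is to turn a global failure of cancellation into a local
one. Manifolds that are $h$-cobordant become equivalent after multiplication by
a line, but torsion can distinguish them; this goes back to Milnor
\cite{Mil61}. We take a region $M\subset\R^{n-1}$ and a block $W$ that is
$h$-cobordant to $M\times[0,1]$, and we stack copies of $W$ to form a column.
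The space $X$ is obtained from $\R^n$ by replacing infinitely many thin
parallel cylinders with such columns. After multiplication by $\R$ all of the
replacements can be undone at once. On the other hand, a bi-Lipschitz chart for
$X$ must be almost affine along the boundary lines of some long piece of a
column. In the limit this gives a flow along an infinite column, and the
torsion that accumulates along the column forbids such a flow.

The almost affine piece is found by looking where the chart nearly attains its
maximal stretch. We take this device from Burago and Kleiner \cite{BK}; see
\cite{EG} for a recent application to trees. Our use of compactness together
with local contractibility of homeomorphism groups follows Cheeger and Kister
\cite{CK}. Torsion invariants for manifolds of bounded geometry were studied by
Attie \cite{Att}, although we need only the classical compact theory.

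Section~\ref{S:prelim} collects the results that we quote and supplies the
required elements of Whitehead groups. In Section~\ref{S:columns} we build the
block, the column, and the space $X$; the key obstruction is
Proposition~\ref{P:nostraight}. The Theorem is proved in
Section~\ref{S:proof}.

\section{Preliminaries}\label{S:prelim}

After fixing notation, we state in \S\ref{s:torsion} and \S\ref{s:top} the
theorems of geometric topology on which we rely. The only proof in this section
is in \S\ref{s:algebra}.

\subsection{Basic Information}\label{s:basic}
Distance in any metric space is written $|z-z'|$, and products carry the
$\ell^2$ product metric. A map $f$ is \emph{$L$-bi-Lipschitz} if
\[
 L^{-1}|z-z'|\le|f(z)-f(z')|\le L|z-z'|\qquad\text{for all }z,z'.
\]
A \emph{Lipschitz $n$-manifold} is a separable metric space that is locally
bi-Lipschitz equivalent to open subsets of $\R^n$. We abbreviate ``piecewise
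linear'' to PL. A PL homeomorphism between compact polyhedra in Euclidean
spaces is bi-Lipschitz; see \cite[\S2]{LV}.

We use the standard way of gluing metric spaces \cite[I.5.24]{BH}. Let $E$ be a
metric space, and let $X_1,X_2,\dots$ be pairwise disjoint metric spaces.
Suppose that each $X_i$ meets $E$ in a non-empty compact set on which the two
metrics agree. Put $A(z):=\{z\}$ for $z\in E$, and $A(z):=X_i\cap E$ for
$z\in X_i\setminus E$. Keep the given distances within each $X_i$, and for all
other pairs set
\begin{equation}\label{E:glue}
 |z-z'|:=\min\bigl\{|z-b|+|b-b'|+|b'-z'| : b\in A(z),\ b'\in A(z')\bigr\}.
\end{equation}
This is a metric on $E\cup\bigcup_iX_i$ that extends all of the given metrics.

\subsection{Whitehead Torsion}\label{s:torsion}
The Whitehead group $\Wh(G)$ of a group $G$ has a natural involution
$\theta\mapsto\bar\theta$. It is induced by transposing matrices over $\Z[G]$
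and replacing each $g\in G$ with $g^{-1}$. A homotopy equivalence
$f\colon P\to Q$ of compact connected polyhedra has a torsion
$\tau(f)\in\Wh(\pi_1Q)$ that depends only on its homotopy class, and
\[
 \tau(g\circ f)=\tau(g)+g_*\tau(f).
\]
We also need the \emph{sum formula}. Suppose that $P=P_1\cup P_2$ and
$Q=Q_1\cup Q_2$ are unions of subpolyhedra, and that $f$ restricts to homotopy
equivalences $f_j\colon P_j\to Q_j$ and
$f_0\colon P_1\cap P_2\to Q_1\cap Q_2$. Then $f$ is a homotopy equivalence, and
$\tau(f)=\tau(f_1)+\tau(f_2)-\tau(f_0)$ once all terms are mapped into
$\Wh(\pi_1Q)$. See \cite[\S\S22--23]{Coh}.

\begin{fact}[Chapman \cite{Cha}]\label{F:chapman}
Every homeomorphism between compact connected polyhedra has torsion zero.
\end{fact}

Let $Y$ be a compact connected orientable PL $n$-manifold. An
\emph{$h$-cobordism from $Y$ to $W$} is a compact PL $(n+1)$-manifold $V$ with
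\[
 \bd V=Y\cup(\bd Y\times[0,1])\cup W,
\]
where $\bd Y=\bd Y\times\{0\}$ and $\bd W=\bd Y\times\{1\}$, such that the
inclusions of $Y$ and $W$ into $V$ are homotopy equivalences. Their torsions
are denoted by $\tau(V,Y)$ and $\tau(V,W)$ and are regarded as elements of
$\Wh(\pi_1Y)$. We identify $\bd W$ with $\bd Y$.

\begin{fact}\label{F:hcob}
Let $Y$ be as above, with $n\ge5$, and let $\theta\in\Wh(\pi_1Y)$.
\begin{enumerate}
\item[\rm(a)] There is an $h$-cobordism $V$ from $Y$ to some $W$ with
$\tau(V,Y)=\theta$.
\item[\rm(b)] For this $h$-cobordism, $\tau(V,W)=(-1)^n\bar\theta$.
\item[\rm(c)] There is a PL homeomorphism $W\times S^1\to Y\times S^1$ that is
the identity on $\bd Y\times S^1$.
\end{enumerate}
\end{fact}

Here (a) is the realization theorem and (b) is the duality theorem; see
\cite[\S\S10--11]{Mil66} and \cite[Chapter~6]{RS}. As for (c), the circle has
Euler characteristic zero, so the $h$-cobordism $V\times S^1$ has torsion zero
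by the product formula \cite{KS}. The relative $s$-cobordism theorem
\cite[Chapter~6]{RS} then extends the product structure of its lateral boundary
to all of $V\times S^1$.

\subsection{Elements of Infinite Order}\label{s:algebra}
Because of the sign in Fact~\ref{F:hcob}(b), odd and even dimensions call for
different fundamental groups. We write $C_k$ for the cyclic group of order $k$.

\begin{lma}\label{L:algebra}
For each $n\ge5$ there are a compact connected PL $(n-1)$-manifold
$M\subset\R^{n-1}$ and an element $\theta\in\Wh(\pi_1M)$ of infinite order such
that $\bar\theta=(-1)^{n+1}\theta$.
\end{lma}

\begin{proof}
First we find such an element in $\Wh(G)$ for some finitely presented
group~$G$.

Suppose $n$ is odd. Let $G:=C_5$, with generator $g$. Then $g+g^{-1}-1$ is a
unit of $\Z[G]$, with inverse $g^2+g^{-2}-1$, and it is fixed by the
involution. Substituting $e^{2\pi i/5}$ for $g$ and taking the absolute value
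of the determinant defines a homomorphism from $\Wh(G)$ to the positive reals.
It sends our unit to $1-2\cos(2\pi/5)\ne1$, so the class of this unit has
infinite order.

Suppose $n$ is even. Let $G:=C_2\times C_3\times\Z^2$, and let $s,t$ generate
the last factor. Put
\[
 R:=\Z[C_3][s^{\pm1}],\qquad A:=R[C_2],\qquad\text{so that}\quad
 \Z[G]=A[t^{\pm1}].
\]
The two characters of $C_2$ identify $A$ with
$\{(x,y)\in R^2: x\equiv y \bmod 2\}$, and the involution of $A$ acts on each
coordinate separately. Each unit $u$ of $R/2R$ determines an invertible
$A$-module
\[
 P(u):=\{(x,y)\in R^2 : ux\equiv y \bmod 2\}.
\]
By the Mayer--Vietoris sequence for units and Picard groups
\cite[Chapter~IX, \S5]{Bass}, the map $u\mapsto P(u)$ is a homomorphism into
$\Pic(A)$ whose kernel consists of the reductions of units of $R$.

Let $\zeta:=e^{2\pi i/3}$. The characters of $C_3$ give maps from $R$ to
$\Z[s^{\pm1}]$ and to $\Z[\zeta][s^{\pm1}]$, and modulo $2$ these yield
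\[
 R/2R=\F_2[s^{\pm1}]\times\F_4[s^{\pm1}].
\]
Take $u:=(s,1)$ and $P:=P(u)$. The two images of a unit of $R$ are monomials in
$s$ with unit coefficients. They have the same degree, because they have the
same reduction in $\F_3[s^{\pm1}]$. Hence $u^k=(s^k,1)$ is the reduction of a
unit only when $k=0$, and $P$ has infinite order in $\Pic(A)$. By means of the
determinant homomorphism $\widetilde K_0(A)\to\Pic(A)$, we see that $[P]$ has
infinite order in $\widetilde K_0(A)$.

Let $e$ be an idempotent matrix over $A$ with image $P$. By the
Bass--Heller--Swan theorem \cite{BHS}, \cite[Chapter~XII, \S7]{Bass}, the rule
\[
 \beta[\operatorname{im}e]:=[te+1-e]
\]
defines an injective homomorphism $\beta\colon\widetilde K_0(A)\to\Wh(G)$. So
$\theta:=\beta[P]$ has infinite order. The image of the conjugate transpose
$e^*$ is the dual of $P$ twisted by the involution, that is,
$P(\bar u^{-1})$. Since $\bar u=u^{-1}$, this is $P$ again. Therefore
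\[
 \bar\theta=[t^{-1}e^*+1-e^*]=-[te^*+1-e^*]=-\beta[P]=-\theta .
\]

It remains to find $M$. There is a set $K\subset\R^{n-1}$ that is homeomorphic
to a finite connected $2$-complex with fundamental group $G$. For $n\ge6$ this
holds because every finite simplicial $2$-complex embeds in $\R^5$. For $n=5$
we have $G=C_5$, and we let $K$ be the image of the closed unit disk under
\[
 \mathbb C\ni z\mapsto\bigl((1-|z|)z,\;z^5\bigr)\in\mathbb C^2=\R^4 .
\]
This map identifies two distinct points exactly when both lie on the unit
circle and they have the same fifth power.

Now $K$ is a retract of an open neighborhood. Inside that neighborhood choose a
compact connected PL $(n-1)$-manifold $M$ containing $K$. Then $G$ is a retract
of $\pi_1M$, so $\Wh(G)\to\Wh(\pi_1M)$ is injective. This map commutes with the
involutions, and the image of our element is as required.
\end{proof}

\subsection{Topological Manifolds}\label{s:top}
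We need the following form of the local contractibility theorem
\cite[Theorem~5.1]{EK}.

\begin{fact}[Edwards--Kirby]\label{F:EK}
Let $N$ be a metrized topological manifold, possibly with boundary, and let
$C'\subset N$ be a compact neighborhood of a compact set $C$. There is a
$\delta>0$ with this property: if a homeomorphism $h$ of $N$ moves each point
of $C'$ by less than $\delta$, then $h$ agrees on $C$ with a compactly
supported homeomorphism of $N$.
\end{fact}

The remaining two facts are not used for part (A). A metric space has the
\emph{disjoint disks property} if any two maps of the closed $2$-disk into it
can be uniformly approximated by maps with disjoint images.

\begin{fact}[Edwards, Quinn]\label{F:EQ}
Let $n\ge5$. If $Z\times\R^k$ is homeomorphic to $\R^{n+k}$ and $Z$ has the
disjoint disks property, then $Z$ is a topological $n$-manifold.
\end{fact}

Indeed, such a $Z$ is a Euclidean neighborhood retract and a homology
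$n$-manifold. Quinn's resolution index is multiplicative and equals $1$ for
manifolds, so $Z$ is a cell-like image of an $n$-manifold \cite{Qui}. Then
Edwards' approximation theorem \cite[\S24]{Dav} applies.

\begin{fact}[Siebenmann \cite{Sie}]\label{F:Sieb}
For $n\ge5$, a contractible topological $n$-manifold without boundary that is
simply connected at infinity is homeomorphic to $\R^n$.
\end{fact}

\section{Blocks and Columns}\label{S:columns}

From now on we fix $n\ge5$, along with $M$ and $\theta$ as in
Lemma~\ref{L:algebra}. Points of $\R^n=\R^{n-1}\times\R$ are written $(x,t)$,
and we call $t$ the \emph{height}. Put
\[
 Y:=M\times[0,1]\subset\R^n\qquad\text{and}\qquad\sigma:=-2\theta .
\]
We identify the fundamental group of $M\times[a,b]$ with that of $M$. Note that
$\sigma$ has infinite order, that $\bd M\neq\emptyset$, and that $\bd Y$ is
connected.

\subsection{The Block}\label{s:block}
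Our replacement for $Y$ is a polyhedron lying over $Y$ in a Euclidean space of
larger dimension. We regard $\R^n$ as the subspace $\R^n\times\{0\}$ of
$\R^n\times\R^q$, and $\rho$ denotes orthogonal projection onto it.

\begin{lma}\label{L:block}
For some $q$ there is a compact connected PL $n$-manifold
$W\subset Y\times\R^q$ with the following properties.
\begin{enumerate}
\item[\rm(a)] $\bd W=\bd Y=W\cap\rho^{-1}(\bd Y)$.
\item[\rm(b)] $\rho\colon W\to Y$ is a homotopy equivalence with torsion
$\sigma$.
\item[\rm(c)] There is a PL homeomorphism $H\colon W\times\R\to Y\times\R$ that
is the identity on $\bd Y\times\R$ and commutes with the unit translation
of~$\R$.
\end{enumerate}
\end{lma}

\begin{proof}
Take $V$ and $W$ from Fact~\ref{F:hcob}. There is a retraction $V\to Y$ that
restricts to the projection on $\bd Y\times[0,1]$, and it has torsion
$-\theta$. Its restriction $\rho_0\colon W\to Y$ is a homotopy equivalence that
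is the identity on the boundary, and
\[
 \tau(\rho_0)=-\theta+(-1)^n\bar\theta=-2\theta=\sigma .
\]
Using PL approximation and collars, we change $\rho_0$ by a homotopy relative
to $\bd W$ so that it is PL and $\rho_0^{-1}(\bd Y)=\bd W$.

Triangulate $W$ so that $\rho_0$ is affine on each simplex and $\bd W$ is a
full subcomplex. Let $q$ be the number of interior vertices. Define
$\mu\colon W\to\R^q$ to be affine on simplices, zero at the boundary vertices,
and a bijection from the interior vertices to the standard basis.

We check that $(\rho_0,\mu)$ is injective. Each $w\in W$ can be written, within
a simplex, as $w=\lambda b+\sum_v\lambda_vv$, where $b\in\bd W$, the $v$ are
interior vertices, and $\lambda=1-\sum_v\lambda_v$. The vector $\mu(w)$
determines all of the $\lambda_v$, and hence $\lambda$. Then
$\rho_0(w)=\lambda b+\sum_v\lambda_v\rho_0(v)$ determines $b$ whenever
$\lambda>0$. So we may identify $W$ with its image under $(\rho_0,\mu)$, and
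(a) and (b) follow.

The homeomorphism in Fact~\ref{F:hcob}(c) is the identity on
$M\times\{0\}\times S^1$, which carries the fundamental groups of both
$W\times S^1$ and $Y\times S^1$. It therefore lifts to a homeomorphism
$W\times\R\to Y\times\R$ that commutes with the deck translation. Since $\bd Y$
is connected, one of the lifts is the identity on $\bd Y\times\R$. This
proves~(c).
\end{proof}

\subsection{The Column}\label{s:column}
Let $T$ be the translation of $\R^n\times\R^q$ that increases height by one.
For integers $a<b$, put
\[
 N:=\bigcup_{j\in\Z}T^jW,\qquad N[a,b]:=\bigcup_{a\le j<b}T^jW,\qquad
 N(-\infty,b]:=\bigcup_{j<b}T^jW .
\]
We call $N$ the \emph{column} and give it the Euclidean metric of
$\R^n\times\R^q$. By Lemma~\ref{L:block}(a), the set of points of $N$ at an
integer height $j$ is the \emph{slice} $M\times\{j\}$. Thus $N$ is a PL
$n$-manifold, it is closed in $\R^n\times\R^q$, and
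\[
 \bd N=\bd M\times\R,\qquad \bd N[a,b]=\bd(M\times[a,b]).
\]
Each slice separates $N$ into two components. Every point of $N[a,b]$ lies
within distance $D:=\diam W$ of $\bd M\times[a,b]$.

After multiplication by a line, the column is standard.

\begin{lma}\label{L:stable}
There is an $L_0\ge1$ such that for each $k\ge1$ there is an
$L_0$-bi-Lipschitz homeomorphism
\[
 N[0,k]\times\R\to M\times[0,k]\times\R
\]
that is the identity on the boundary.
\end{lma}

\begin{proof}
The translates of the map in Lemma~\ref{L:block}(c) fit together to give a PL
homeomorphism $H\colon N\times\R\to M\times\R\times\R$. It is enough to show
that $H$ is bi-Lipschitz, since its restrictions are then the desired maps.

Now $H$ commutes with a group $\Z^2$ of translations that acts cocompactly on
$N\times\R$. Hence $|H(p)-p|\le C$ for some constant $C>0$. If
$|p-p'|\ge4C$, then $|H(p)-H(p')|/|p-p'|$ lies in $[1/2,3/2]$. Any other pair
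can be translated into one fixed compact polyhedron, on which the PL embedding
$H$ is bi-Lipschitz.
\end{proof}

Without the extra line, torsion counts the blocks.

\begin{lma}\label{L:count}
If there is a homeomorphism $c\colon N[a,b]\to N[a,b']$ that is the identity on
$M\times\{a\}$, then $b=b'$.
\end{lma}

\begin{proof}
Let $p\colon N[a,b]\to M$ and $p'\colon N[a,b']\to M$ be the projections. The
map $\rho$ has torsion $\sigma$ on each block and is the identity on each
slice. So by the sum formula, $p$ and $p'$ are homotopy equivalences with
\[
 \tau(p)=(b-a)\sigma,\qquad\tau(p')=(b'-a)\sigma .
\]
The inclusion $M=M\times\{a\}\to N[a,b]$ is a right inverse of $p$, and so it
is a homotopy equivalence. It is also a right inverse of $p'\circ c$. Therefore
$p'\circ c$ is homotopic to $p$, and Fact~\ref{F:chapman} gives
$\tau(p)=\tau(p')$. As $\sigma$ has infinite order, $b=b'$.
\end{proof}

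\subsection{Straight Embeddings}\label{s:straight}
We call a map $F\colon N\to\R^n$ \emph{straight} if there is a vector
$v\in\R^n$ such that
\begin{equation}\label{E:straight}
 F(y,t)=F(y,0)+tv\qquad\text{for all }y\in\bd M,\ t\in\R .
\end{equation}
This is a condition on the boundary of the column only.

\begin{prop}\label{P:nostraight}
There is no straight bi-Lipschitz embedding $N\to\R^n$.
\end{prop}

To prepare for the proof, let $\mcH$ be the group of all homeomorphisms of $N$
that move points by a bounded distance. Write $N^-:=N(-\infty,0]$, and let
$\mcG$ be the set of those $h\in\mcH$ for which
\[
 h(N^-)=c(N^-)\quad\text{for some compactly supported homeomorphism $c$ of $N$.}
\]

\begin{lma}\label{L:group}
The set $\mcG$ has the following properties.
\begin{enumerate}
\item[\rm(a)] $\mcG$ is a subgroup of $\mcH$.
\item[\rm(b)] There is a $\delta>0$ such that $\mcG$ contains every $h\in\mcH$
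that moves each point of $N[-1,1]$ by less than $\delta$.
\item[\rm(c)] If $T^k\in\mcG$, then $k=0$.
\end{enumerate}
\end{lma}

\begin{proof}
(a) Suppose $h(N^-)=c(N^-)$ and $h'(N^-)=c'(N^-)$, where $c$ and $c'$ have
compact support. Then
\[
 hh'(N^-)=(hc'h^{-1})\,c\,(N^-)\qquad\text{and}\qquad
 h^{-1}(N^-)=(h^{-1}c^{-1}h)(N^-),
\]
and the maps on the right have compact support.

\smallskip\noindent
(b) Apply Fact~\ref{F:EK} with $C:=M\times\{0\}$ and $C':=N[-1,1]$. For $h$ as
in (b) we obtain a compactly supported $c$ with $c(C)=h(C)$. Both
$h(N^-\setminus C)$ and $c(N^-\setminus C)$ are components of
$N\setminus h(C)$. Each contains all points of sufficiently negative height, so
they coincide. Hence $h(N^-)=c(N^-)$.

\smallskip\noindent
(c) Suppose $c$ has compact support and $c(N^-)=N(-\infty,k]$. Choose an
integer $a<\min\{0,k\}$ such that $c$ is the identity on $N(-\infty,a]$. Then
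$c$ maps $N[a,0]$ onto $N[a,k]$, and Lemma~\ref{L:count} gives $k=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:nostraight}]
Suppose that $F\colon N\to\R^n$ is $L$-bi-Lipschitz and satisfies
\eqref{E:straight}. Then $v\ne0$.

First we show that $F(N)$ is a union of lines parallel to $v$. By
\eqref{E:straight} this is true of $F(\bd N)$. The set $F(N)$ is closed because
$N$ is complete, and $F(N\setminus\bd N)$ is open by invariance of domain. So
if a line parallel to $v$ misses $F(\bd N)$, then its intersection with $F(N)$
is both open and closed in the line. The claim follows.

We can therefore define
\[
 \varphi_a(z):=F^{-1}\bigl(F(z)+av\bigr)\qquad(z\in N,\ a\in\R).
\]
These maps form a one-parameter group of $L^2$-bi-Lipschitz homeomorphisms of
$N$, and $\varphi_a$ moves points by at most $L|a||v|$. By
Lemma~\ref{L:group}(b), $\varphi_a\in\mcG$ when $|a|$ is small. Then
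Lemma~\ref{L:group}(a) gives
\begin{equation}\label{E:flow}
 \varphi_a\in\mcG\qquad\text{for all }a\in\R .
\end{equation}

Next we compare this flow with $T$. On $\bd N$ we have
$\varphi_a(y,t)=(y,t+a)$. Thus for $k=1,2,\dots$ the maps
\[
 \psi_k:=T^{-k}\varphi_k\in\mcH
\]
fix $\bd N$ pointwise. They are $L^2$-bi-Lipschitz, because $T$ is an isometry.
By the Arzel\`a--Ascoli theorem some subsequence converges uniformly on
$N[-1,1]$. So there are $j\ne k$ such that for all $z\in N[-1,1]$,
\[
 |\psi_j^{-1}\psi_k(z)-z|\le L^2\,|\psi_k(z)-\psi_j(z)|<\delta .
\]
According to Lemma~\ref{L:group}(b), the map
$\psi_j^{-1}\psi_k=\varphi_{-j}\,T^{j-k}\,\varphi_k$ belongs to $\mcG$. In view
of \eqref{E:flow}, so does $T^{j-k}$. This contradicts
Lemma~\ref{L:group}(c).
\end{proof}

\subsection{The Space $X$}\label{s:X}
We choose pairwise disjoint sets
\[
 M_i=a_i+r_iM\subset(0,1)^{n-1},\qquad r_i=1/k_i,\quad k_i\in\{1,2,\dots\},
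\]
as follows. List the open balls in $(0,1)^{n-1}$ with rational centers and
radii as $B_1,B_2,\dots$. At step $l$, do nothing if $B_l$ is covered by the
finitely many copies of $M$ already chosen. Otherwise, place one new copy, of
scale at most $1/l$, in the uncovered part of $B_l$, which is open. Put
\[
 S:=(0,1)^{n-1}\setminus\bigcup_i\inte M_i .
\]

\begin{lma}\label{L:S}
The set $S$ contains every $\bd M_i$. Each neighborhood of each point of $S$
contains copies $M_i$ with arbitrarily small $r_i$.
\end{lma}

\begin{proof}
The first assertion holds because the $M_i$ are disjoint. If $B_l$ is covered
by finitely many of these disjoint compact sets, then, being connected and
open, it lies in the interior of one of them. So a new copy is placed in every
$B_l$ that meets $S$. Any neighborhood of a point of $S$ contains infinitely
many such balls.
\end{proof}

Consider the disjoint cylinders $Q_i:=M_i\times[0,1]$, and set
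\[
 E:=\R^n\setminus\bigcup_i\inte Q_i,\qquad
 X_i:=(a_i,0,0)+r_i\,N[0,k_i]\subset Q_i\times\R^q .
\]
We give these sets their Euclidean metrics. The $X_i$ are pairwise disjoint,
and $X_i\cap E=\bd X_i=\bd Q_i$. Our space is
\[
 X:=E\cup\bigcup_iX_i ,
\]
with the metric \eqref{E:glue}. It contains $S\times(0,1)$, as a subset of $E$,
with the Euclidean metric.

\section{Proof of the Main Theorem}\label{S:proof}

Throughout this section $X$ is the space defined in \S\ref{s:X}. We treat the
three parts of the Theorem in order.

\subsection{Proof of (A)}\label{s:A}
We begin by parametrizing $X\times\R$. Rescaling the maps in
Lemma~\ref{L:stable} gives $L_0$-bi-Lipschitz homeomorphisms
$X_i\times\R\to Q_i\times\R$ that are the identity on $\bd Q_i\times\R$.
Together with the identity on $E\times\R$, they define a bijection
\[
 \Phi\colon X\times\R\to\R^{n+1}.
\]
We claim that $\Phi$ is $2L_0$-bi-Lipschitz. We need only consider points
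$p=(z,s)$ and $p'=(z',s')$ for which $z,z'$ do not lie in a common $X_i$.

Choose $b,b'$ that realize the minimum in \eqref{E:glue}. As $\Phi$ fixes
$(b,s)$ and $(b',s')$,
\begin{align*}
 |\Phi(p)-\Phi(p')|&\le L_0|z-b|+|b-b'|+|s-s'|+L_0|b'-z'|\\
 &\le L_0\bigl(|z-z'|+|s-s'|\bigr)\le2L_0|p-p'| .
\end{align*}
For the opposite estimate, follow the segment from $\Phi(p)$ to $\Phi(p')$. If
$z\in E$, let $w:=\Phi(p)$. If $z\in X_i\setminus E$, let $w$ be the first
point of the segment that lies in $\bd Q_i\times\R$. Define $w'$ in the same
way, starting from the other end. The cylinders are disjoint, so the points
$\Phi(p),w,w',\Phi(p')$ occur on the segment in this order. Also $w$ and $w'$
lie in $E\times\R$ and are fixed by $\Phi$. Hence
\[
 |p-p'|\le L_0|\Phi(p)-w|+|w-w'|+L_0|w'-\Phi(p')|\le L_0|\Phi(p)-\Phi(p')| ,
\]
and the claim is proved.

\smallskip
Now let $U$ be a neighborhood in $X$ of a point $(x_0,t_0)\in S\times(0,1)$,
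and suppose that $f\colon U\to\R^n$ is $L$-bi-Lipschitz. From $f$ we will
produce a straight bi-Lipschitz embedding of $N$.

Choose an open ball $B\subset(0,1)^{n-1}$ about $x_0$, an open interval
$J\subset(0,1)$ about $t_0$, and an $\varepsilon>0$, such that $U$ contains the
$\varepsilon$-neighborhood of $(S\cap B)\times J$. Define the maximal vertical
stretch
\[
 \Lambda:=\sup\left\{\frac{|f(x,b)-f(x,a)|}{b-a} :
 x\in S\cap B,\ a,b\in J,\ a<b\right\}\in[L^{-1},L].
\]
Fix a dense sequence $y_1,y_2,\dots$ in $\bd M$.

Let $k\ge1$ be an integer. There are $x\in S\cap B$, points $a<b$ in $J$, and a
unit vector $e_k\in\R^n$ with
\begin{equation}\label{E:nearmax}
 \langle f(x,b)-f(x,a),e_k\rangle>(\Lambda-k^{-3})(b-a).
\end{equation}
This strict inequality survives small changes of $x$ within $S$ and small
changes of $a$ and $b$. So by Lemma~\ref{L:S} we can choose a copy
$M_i\subset B$, of scale $r:=r_i<\varepsilon/D$, and adjust $a$ and $b$, so
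that
\[
 a,b\in2kr\Z\qquad\text{and}\qquad
 \text{\eqref{E:nearmax} holds for every }x\in\bd M_i .
\]

For $x\in\bd M_i$ and an interval $I=[\alpha,\beta]\subset[a,b]$, define the
\emph{deficit}
\[
 \Delta(x,I):=\Lambda(\beta-\alpha)-\langle f(x,\beta)-f(x,\alpha),e_k\rangle .
\]
It is additive under subdivision of $I$. Since $\bd M_i\subset S\cap B$, it is
also non-negative. Put $x_l:=a_i+ry_l\in\bd M_i$. By \eqref{E:nearmax},
\[
 \sum_{l=1}^k\Delta(x_l,[a,b])<k^{-2}(b-a).
\]
Divide $[a,b]$ into intervals of length $2kr$. One of them, say
$I_k=[t_k-kr,\,t_k+kr]$, satisfies
\begin{equation}\label{E:window}
 \sum_{l=1}^k\Delta(x_l,I_k)<\frac{2r}{k}.
\end{equation}

Because $t_k\in r\Z$, the similarity $\iota_k(z):=(a_i,t_k,0)+rz$ maps
$N[-k,k]$ into $X_i$. Its image lies within distance $rD<\varepsilon$ of
$\bd M_i\times I_k$, and hence in $U$. Thus
\[
 F_k(z):=\frac{f(\iota_k(z))-f(\iota_k(y_1,0))}{r}
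\]
defines an $L$-bi-Lipschitz map $F_k\colon N[-k,k]\to\R^n$ with
$F_k(y_1,0)=0$. For $l\le k$ and $-k\le\alpha<\beta\le k$, the definition of
$\Lambda$ and \eqref{E:window} give
\begin{equation}\label{E:almost}
\begin{split}
 |F_k(y_l,\beta)-F_k(y_l,\alpha)|&\le\Lambda(\beta-\alpha),\\
 \langle F_k(y_l,\beta)-F_k(y_l,\alpha),e_k\rangle
 &\ge\Lambda(\beta-\alpha)-2/k .
\end{split}
\end{equation}

Now let $k\to\infty$. Along a subsequence, $e_k$ converges to a unit vector
$e$, and $F_k$ converges locally uniformly to an $L$-bi-Lipschitz map
$F\colon N\to\R^n$. By \eqref{E:almost}, the vector
$F(y_l,\beta)-F(y_l,\alpha)$ has length at most $\Lambda(\beta-\alpha)$, while
its component in the direction $e$ is at least $\Lambda(\beta-\alpha)$.
Therefore
\[
 F(y_l,\beta)-F(y_l,\alpha)=(\beta-\alpha)\Lambda e
 \qquad\text{for all $l$ and all $\alpha<\beta$}.
\]
The points $y_l$ are dense in $\bd M$, so $F$ is straight, with $v=\Lambda e$.
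This contradicts Proposition~\ref{P:nostraight}. We conclude that no
neighborhood of any point of the non-empty set $S\times(0,1)$ admits a
bi-Lipschitz embedding into~$\R^n$. \qed

\begin{rmk}
There is also a quantitative failure of cancellation among PL manifolds. Let
$X^j$ be the PL manifold obtained by replacing only the cylinders
$Q_1,\dots,Q_j$, with the metric \eqref{E:glue}. The first half of the proof
shows that every $X^j\times\R$ is $2L_0$-bi-Lipschitz equivalent to
$\R^{n+1}$. However, there is no $K$ such that infinitely many $X^j$ admit
$K$-bi-Lipschitz embeddings into $\R^n$. Indeed, the sets
$E\cup X_1\cup\dots\cup X_j$ lie isometrically in $X^j$ and exhaust $X$, so
the Arzel\`a--Ascoli theorem would give a $K$-bi-Lipschitz embedding of $X$.
\end{rmk}

\subsection{Proof of (B)}\label{s:B}
Let $\Psi\colon Z\times\R^k\to\R^{n+k}$ be a bi-Lipschitz homeomorphism, and
let $p\colon\R^{n+k}\to Z$ be $\Psi^{-1}$ followed by the projection. Then $p$
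is Lipschitz. By Fact~\ref{F:EQ}, it suffices to verify the disjoint disks
property for $Z$.

Let $f_1,f_2$ be maps of the closed disk $\mathbb D$ into $Z$. Approximate
$\Psi(f_j,0)$ by Lipschitz maps $g_j\colon\mathbb D\to\R^{n+k}$, so that
$p\circ g_j$ approximates $f_j$. For $w\in\R^{n+k}$, the images of $p\circ g_1$
and $p\circ(g_2+w)$ meet only if
\[
 w=\Psi\bigl(p(g_1(x)),s\bigr)-g_2(x')
 \qquad\text{for some }x,x'\in\mathbb D,\ s\in\R^k .
\]
The right side is a Lipschitz function of $k+4$ real variables. Since
$k+4<n+k$, its range has measure zero. So there are arbitrarily small $w$ for
which the two images are disjoint, and $Z$ is a topological $n$-manifold.

In particular, $X$ is a topological manifold. It is contractible and proper,
because $X\times\R$ is bi-Lipschitz equivalent to $\R^{n+1}$. Outside a bounded
set it coincides with $\R^n$, so it is simply connected at infinity.
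Fact~\ref{F:Sieb} now shows that $X$ is homeomorphic to $\R^n$. \qed

\subsection{Proof of (C)}\label{s:C}
With $\Phi$ as in \S\ref{s:A}, define
\[
 g_a\bigl(\Phi(z,s)\bigr):=\Phi(z,s+a)\qquad(a\in\R).
\]
These maps form a one-parameter group of $4L_0^2$-bi-Lipschitz homeomorphisms
of $\R^{n+1}$, and each orbit $\Phi(\{z\}\times\R)$ is a $2L_0$-bi-Lipschitz
image of $\R$. Since $X$ is homeomorphic to $\R^n$, the group is topologically
conjugate to a group of translations.

Suppose that a bi-Lipschitz homeomorphism $G$ of $\R^{n+1}$ carries the orbits
onto parallel lines. After a rotation,
\[
 G\circ\Phi\,(\{z\}\times\R)=\{h(z)\}\times\R
\]
for some map $h\colon X\to\R^n$. The distance between the sets $\{z\}\times\R$
and $\{z'\}\times\R$ is $|z-z'|$, and the distance between their images is
$|h(z)-h(z')|$. Since $G\circ\Phi$ is bi-Lipschitz, so is $h$. This
contradicts~(A). \qed

\medskip
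The hypothesis $n\ge5$ entered the proof of (A) in two places: in finding a
region of $\R^{n-1}$ with a suitable Whitehead group, and in
Fact~\ref{F:hcob}. We do not know whether every bi-Lipschitz factor of
$\R^{n+1}$ is bi-Lipschitz equivalent to $\R^n$ when $n$ is $2$, $3$, or $4$.

\begin{thebibliography}{Sem96b}

\bibitem[Att94]{Att} O.~Attie, \emph{Quasi-isometry classification of some
manifolds of bounded geometry}, Math. Z. \textbf{216} (1994), 501--527.

\bibitem[Bas68]{Bass} H.~Bass, \emph{Algebraic $K$-theory}, Benjamin, New York,
1968.

\bibitem[BHS64]{BHS} H.~Bass, A.~Heller, and R.~G. Swan, \emph{The Whitehead
group of a polynomial extension}, Publ. Math. IH\'ES \textbf{22} (1964),
61--79.

\bibitem[Bin59]{Bing} R.~H. Bing, \emph{The cartesian product of a certain
nonmanifold and a line is $E^4$}, Ann. of Math. (2) \textbf{70} (1959),
399--412.

\bibitem[BH99]{BH} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of
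non-positive curvature}, Springer, Berlin, 1999.

\bibitem[BK98]{BK} D.~Burago and B.~Kleiner, \emph{Separated nets in Euclidean
space and Jacobians of biLipschitz maps}, Geom. Funct. Anal. \textbf{8} (1998),
273--282.

\bibitem[Cha74]{Cha} T.~A. Chapman, \emph{Topological invariance of Whitehead
torsion}, Amer. J. Math. \textbf{96} (1974), 488--497.

\bibitem[CK70]{CK} J.~Cheeger and J.~M. Kister, \emph{Counting topological
manifolds}, Topology \textbf{9} (1970), 149--151.

\bibitem[Coh73]{Coh} M.~M. Cohen, \emph{A course in simple-homotopy theory},
Springer, New York, 1973.

\bibitem[Dav86]{Dav} R.~J. Daverman, \emph{Decompositions of manifolds},
Academic Press, Orlando, 1986.

\bibitem[EK71]{EK} R.~D. Edwards and R.~C. Kirby, \emph{Deformations of spaces
of imbeddings}, Ann. of Math. (2) \textbf{93} (1971), 63--88.

\bibitem[EG26]{EG} S.~Eriksson-Bique and M.~Garg, \emph{On universal elements
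for doubling geodesic trees}, arXiv:2609.09110 (2026).

\bibitem[HS97]{HS} J.~Heinonen and S.~Semmes, \emph{Thirty-three yes or no
questions about mappings, measures, and metrics}, Conform. Geom. Dyn.
\textbf{1} (1997), 1--12.

\bibitem[HW10]{HW} J.~Heinonen and J.-M. Wu, \emph{Quasisymmetric
nonparametrization and spaces associated with the Whitehead continuum}, Geom.
Topol. \textbf{14} (2010), 773--798.

\bibitem[KS65]{KS} K.~W. Kwun and R.~H. Szczarba, \emph{Product and sum
theorems for Whitehead torsion}, Ann. of Math. (2) \textbf{82} (1965),
183--190.

\bibitem[Laa02]{Laa} T.~J. Laakso, \emph{Plane with $A_\infty$-weighted metric
not bilipschitz embeddable to $\R^n$}, Bull. London Math. Soc. \textbf{34}
(2002), 667--676.

\bibitem[LV77]{LV} J.~Luukkainen and J.~V\"ais\"al\"a, \emph{Elements of
Lipschitz topology}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{3} (1977),
85--122.

\bibitem[Mil61]{Mil61} J.~Milnor, \emph{Two complexes which are homeomorphic
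but combinatorially distinct}, Ann. of Math. (2) \textbf{74} (1961), 575--590.

\bibitem[Mil66]{Mil66} J.~Milnor, \emph{Whitehead torsion}, Bull. Amer. Math.
Soc. \textbf{72} (1966), 358--426.

\bibitem[PW14]{PW} P.~Pankka and J.-M. Wu, \emph{Geometry and quasisymmetric
parametrization of Semmes spaces}, Rev. Mat. Iberoam. \textbf{30} (2014),
893--960.

\bibitem[Qui87]{Qui} F.~Quinn, \emph{An obstruction to the resolution of
homology manifolds}, Michigan Math. J. \textbf{34} (1987), 285--291.

\bibitem[RS72]{RS} C.~P. Rourke and B.~J. Sanderson, \emph{Introduction to
piecewise-linear topology}, Springer, New York, 1972.

\bibitem[Sem96a]{Sem96a} S.~Semmes, \emph{Good metric spaces without good
parameterizations}, Rev. Mat. Iberoam. \textbf{12} (1996), 187--275.

\bibitem[Sem96b]{Sem96b} S.~Semmes, \emph{On the nonexistence of bilipschitz
parameterizations and geometric problems about $A_\infty$-weights}, Rev. Mat.
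Iberoam. \textbf{12} (1996), 337--410.

\bibitem[Sem01]{Sem01} S.~Semmes, \emph{Some topics concerning homeomorphic
parameterizations}, Publ. Mat. \textbf{45} (2001), 3--67.

\bibitem[Sie68]{Sie} L.~C. Siebenmann, \emph{On detecting Euclidean space
homotopically among topological manifolds}, Invent. Math. \textbf{6} (1968),
245--261.

\bibitem[SS79]{SS} L.~Siebenmann and D.~Sullivan, \emph{On complexes that are
Lipschitz manifolds}, Geometric topology (Athens, Ga., 1977), Academic Press,
New York, 1979, 503--525.

\end{thebibliography}

\end{document}
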